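# Closed characteristics with a common period on compact convex hypersurfaces in $\mathbf R^{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma\subset\mathbf R^{2n}$ be a smooth compact convex hypersurface of positive Gaussian curvature. The following results are proved, with no assumption on the number or the nondegeneracy of the closed characteristics. If the closed characteristics on $\Sigma$ have a common period, then every characteristic on $\Sigma$ is closed. If they all have the same minimal period, then $\Sigma$ is Zoll. If the action spectrum has a gap as long as the least period, then every closed characteristic of least period is elliptic. The first two statements answer a question of Cristofaro-Gardiner and Mazzucchelli for convex hypersurfaces in all dimensions.

## 1. Introduction and main results

**1.1. Main results.** Let $\mathcal H(2n)$ be the set of compact $C^\infty$ hypersurfaces $\Sigma\subset\mathbf R^{2n}$ of positive Gaussian curvature which bound a convex set $C$ with $0$ in its interior. Let $j_C$ be the gauge function of $C$ and put $H=j_C^2$. The characteristics on $\Sigma$ are the solutions of
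$$\dot x=JH'(x),\qquad x(t)\in\Sigma,\qquad J=\begin{pmatrix}0&-I\\ I&0\end{pmatrix}.\tag{1.1}$$
Their flow is denoted by $\varphi_t$. A *closed characteristic* is a pair $(\tau,x)$ with $\tau>0$ and $x(\tau)=x(0)$. In this normalization the period $\tau$ equals the action.

The set of all periods, minimal or not, is the *action spectrum* $\mathrm{Spec}(\Sigma)$. It is closed and has a least element $c>0$. A closed characteristic of period $c$ is a *systole*. A number $L>0$ is a *common period* if every periodic point of the flow is fixed by $\varphi_L$. The hypersurface is *Besse* if all its characteristics are closed, and *Zoll* if they also have the same minimal period.

By a theorem of A. Wadsley [Wa] of 1975, a Besse hypersurface has a common period. The converse is a different kind of statement: its hypothesis concerns only the orbits that happen to be closed, and its conclusion concerns all orbits. In [CGM] of 2020, D. Cristofaro-Gardiner and M. Mazzucchelli proved the converse for Reeb flows on closed three-manifolds and asked whether it holds in higher dimensions. Their proof uses embedded contact homology, which is special to dimension three. In [GGM] of 2021, V. Ginzburg, B. Gürel and M. Mazzucchelli showed that $\Sigma\in\mathcal H(2n)$ is Besse exactly when $n$ consecutive Ekeland–Hofer minimax values coincide. That criterion requires more than a knowledge of the periods.

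The following results settle the question in the class $\mathcal H(2n)$.

**Theorem 1.1.** *Let $\Sigma\in\mathcal H(2n)$. If the closed characteristics on $\Sigma$ have a common period $L$, then $\varphi_L=\mathrm{id}$.*

**Corollary 1.1.** *Let $\Sigma\in\mathcal H(2n)$.*

(i) *If all closed characteristics have the same minimal period, then $\Sigma$ is Zoll.*

(ii) *If $\Sigma$ is not Besse, then either two minimal periods have irrational ratio, or the minimal periods take infinitely many values.*

Theorem 1.1 is a case of a criterion involving only the set $\mathrm{Spec}(\Sigma)$.

**Theorem 1.2.** *Let $\Sigma\in\mathcal H(2n)$. Suppose that for some $L>0$,*
$$\mathrm{Spec}(\Sigma)\cap(jL-c,\,jL+c)\subset\{jL\}\qquad\text{for all }j\in\mathbf N.\tag{1.2}$$
*Then $\Sigma$ is Besse. In particular, $\Sigma$ is Besse if $\mathrm{Spec}(\Sigma)\subset c\mathbf N$.*

**Theorem 1.3.** *Let $\Sigma\in\mathcal H(2n)$. If $\mathrm{Spec}(\Sigma)\cap(mc,(m+1)c)=\emptyset$ for some $m\in\mathbf N$, then every systole is elliptic.*

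The closest earlier results in higher dimensions assume that there are only finitely many closed characteristics up to iteration and time shift. Under that assumption, Y. Long and C. Zhu [LZ] found orbits with irrational mean index. E. Çineli, V. Ginzburg and B. Gürel [CGG] showed that the homologically visible orbits have distinct actions. In the other direction, M. Mazzucchelli and M. Radeschi [MR] described the convex hypersurfaces already known to be Besse. A case of the corresponding problem for geodesics on $S^2$ was treated in [MS].

Ellipsoids illustrate the statements. The periods on $\{\sum_k\pi|z_k|^2/a_k=1\}$ are the multiples of the $a_k$. There is a common period exactly when the $a_k$ are commensurable, and then every orbit is closed.

Two parts of the three-dimensional theorem are not extended here. We do not treat nonconvex hypersurfaces. We also do not treat the case where $\mathrm{Spec}(\Sigma)\subset\tau\mathbf N$ for some $\tau<c$ while the minimal periods are unbounded.

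**1.2. Maslov-type indices and splitting numbers.** For a closed characteristic $(\tau,x)$, let $\gamma_x:[0,\tau]\to\mathrm{Sp}(2n)$ be the fundamental solution of $\dot z=JH''(x)z$. As in [LZ], $(i(\gamma,m),\nu(\gamma,m))$ denotes the Maslov-type index and nullity of the $m$-th iterate of a path $\gamma$. For $M\in\mathrm{Sp}(2n)$, the splitting numbers are $S^\pm_M(\omega)$, and $e(M)$ is the total algebraic multiplicity of the eigenvalues on the unit circle. The orbit is *elliptic* if $e(\gamma_x(\tau))=2n$. The facts we use about these quantities are stated in Section 6.

For a systole $y$ we write $\gamma=\gamma_y$, $M=\gamma(c)$, and
$$i_m=i(\gamma,m)-n,\qquad \nu_m=\nu(\gamma,m)-1 .$$
Since $H$ is homogeneous of degree two, $M$ fixes both $y(0)$ and $\dot y(0)$. Hence $\nu_m\ge1$.

**1.3. Variational setting of the problem.** Let $G$ be the Legendre transform of $H$. It is homogeneous of degree two and smooth away from $0$. Its gradient $G'=(H')^{-1}$ is Lipschitz, and $G-\frac\kappa2|\cdot|^2$ is convex for some $\kappa>0$.

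Let $E$ be the space of $u\in L^2(\mathbf R/\mathbf Z,\mathbf R^{2n})$ with mean zero, and let $\Pi u$ be the primitive of mean zero. We use Clarke's dual action (cf. [Ek]) in the form
$$Q_t(u)=\int_0^1G(-Ju)\,ds-tA(u),\qquad A(u)=\frac12\int_0^1(J\Pi u,u)\,ds .$$
A point $u\neq0$ is critical for $Q_t$ if and only if $x=G'(-Ju)$ is a $1$-periodic solution of $\dot x=tJH'(x)$. In that case $Q_t(u)=0$. Thus the rays of nonzero critical points correspond to the points of $\mathrm{Fix}(\varphi_t)$.

Put
$$X^t=\{u\in E\setminus\{0\}\mid Q_t(u)\le0\}/\mathbf R_+ .$$
These spaces increase with $t$, and $S^1=\mathbf R/\mathbf Z$ acts on them by time shift. Since $A(u(q\,\cdot))=A(u)/q$, the fixed set of $\mathbf Z_q\subset S^1$ satisfies
$$(X^t)^{\mathbf Z_q}\cong X^{t/q}.\tag{1.3}$$
After rescaling time, $X^t$ is also the space of rays of nonzero $u\in L^2([0,t],\mathbf R^{2n})$ of mean zero with
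$$\int_0^tG(-Ju)\,ds\le A(u).\tag{1.4}$$
Here $A(u)$ is the symplectic area enclosed by a primitive of $u$.

Cohomology is Alexander–Spanier cohomology with coefficients in a field.

**1.4. Main ideas and sketch of proofs.** The starting point is the common index jump of Long and Zhu [LZ]. At suitable iteration times, the indices of finitely many orbits jump together across one interval. All minimax classes with degree in that interval must then be carried by the iterates at which the jump occurs. If these iterates have the same action, many minimax values coincide.

Two obstacles arise in our problem. First, the closed characteristics may form an arbitrary compact set with continuously varying Floquet multipliers, so they need not jump together. Second, Jordan blocks can shorten the interval, so that it holds only $[n/2]+1$ classes, whereas we need $n$.

The new step removes the first obstacle. Appending a systole $y$ to a loop contracts $X^T$ inside $X^{T+c}$, and for $T=mc$ this contraction meets only one critical point at level $T+c$. If $(T,T+c)$ is a gap of the spectrum, the cohomology of the whole sublevel set is therefore confined between degrees determined by the single orbit $y$. The iteration inequality of [LZ] leaves exactly one possible degree. So the sublevel set is a cohomology sphere, and the index jump of one systole serves as the common jump of all orbits.

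For the second obstacle, we show that the systoles form a closed manifold which is a rational cohomology sphere. This yields a systole with no Jordan block at the eigenvalue $1$. Its index jump has the full length $2n$.

Several ingredients have precedents. That homology classes die within an action interval of length $c$ is known in symplectic homology [GS], [AK]. Concatenation at a critical level is familiar from loop products [GH]. The use of Smith theory to pass from large actions to small ones is taken from [CGG]. The final Lusternik–Schnirelmann step is that of [GGM].

Section 2 gives a finite-dimensional reduction. Section 3 determines the sublevel sets at a gap. Section 4 constructs the systole with a full index jump. Section 5 proves the main results, and Section 6 lists the quoted facts.

## 2. The finite-dimensional reduction

The reduction is standard (cf. [EH], [GGM]). We include it because its precise form matters below.

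Fix $b>0$ larger than all levels under consideration, and an integer $N>b/(\pi\kappa)$. Let $F\subset E$ be spanned by the loops $e^{2\pi kJs}v$ with $1\le k\le N$ and $v\in\mathbf R^{2n}$.

**Lemma 2.1.** *There are an invariant open subset $O$ of the unit sphere of $F$ and an invariant $C^1$ function $f:O\to(0,b)$ whose sublevel sets $D^t=\{f\le t\}$, $t<b$, are compact. There are equivariant maps $\mathrm{pr}:X^t\to D^t$ and $\rho:D^t\to X^t$, independent of $t$, with the following properties.*

(i) *They are mutually inverse equivariant homotopy equivalences. If $u\in X^t$ and $f(\mathrm{pr}\,u)=t$, then $u=\rho(\mathrm{pr}\,u)$.*

(ii) *The critical set $K_t$ of $f$ at level $t$ corresponds under $\rho$ to the rays of nonzero critical points of $Q_t$. In particular $K_t\cong\mathrm{Fix}(\varphi_t)$.*

(iii) *Near its critical set, $f$ is smooth and $\rho$ is smooth as a map into $C^0$. At the point given by a closed characteristic $(t,x)$, the Morse index of $f$ is $i(\gamma_x,1)-n$ and the nullity is $\nu(\gamma_x,1)-1$.*

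*Proof.* In Fourier coefficients, $A(u)=\sum_{k\ne0}|u_k|^2/(4\pi k)$. Hence, for $0\le t\le b$ and $v\in F$, the function $w\mapsto Q_t(v+w)$ is uniformly strongly convex on $F^\perp$. Its unique minimizer $w(t,v)$ depends continuously on $(t,v)$. The minimum value $q(t,v)$ is $C^1$ and homogeneous of degree two in $v$.

For $v\neq0$ we have $q(0,v)>0$, and $\partial_tq=-A(v+w(t,v))$ is negative wherever $q\le0$. Let $O$ be the set of unit vectors with $q(b,v)<0$. Let $f(v)$ be the unique zero of $q(\cdot,v)$. Then $f$ is $C^1$, and $D^t=\{|v|=1,\ q(t,v)\le0\}$ is compact.

As $Q_t>0$ on $F^\perp\setminus\{0\}$, every $u\in X^t$ has a nonzero component in $F$. Let $\mathrm{pr}\,u$ be that component, normalized, and put $\rho(v)=v+w(f(v),v)$. The fibre of $\mathrm{pr}:X^t\to D^t$ over $v$ is the convex set $\{w\mid Q_t(v+w)\le0\}$. It contains the point given by $\rho(v)$, and it reduces to that point if $f(v)=t$. This proves (i). Since $df$ is a positive multiple of $\partial_vq$ on the sphere, and the radial derivative $2q$ vanishes, (ii) follows.

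For (iii), put $u=v+w(t,v)$. The equation for the minimizer says
$$u=JH'(t\Pi u+\xi)\qquad\text{for some }\xi\in F\oplus\mathbf R^{2n}.$$
Therefore $u$ depends continuously on $(t,v)$ in the $C^0$ norm. At a critical point $u$ vanishes nowhere, so nearby the equation for $w$ is smooth on $F^\perp\cap C^0$. Its linearization is Fredholm of index zero and is injective by strong convexity. The implicit function theorem gives the asserted smoothness.

Finally, $\partial_v^2q$ has the same index and nullity as $Q_t''(u)$, which are given by Theorem 6.1. Passing to the unit sphere removes one null direction, the radial one. $\square$

For a systole $y$, let $y^m\in K_{mc}$ denote its $m$-th iterate. It has index $i_m$ and nullity $\nu_m$. The minimum of $f$ is a critical value, so it equals $c$. Hence $i_1=0$, that is, $i(\gamma,1)=n$. Theorem 6.3 now gives
$$i_{m+1}\ \ge\ i_m+\nu_m+1+\Big(n-\frac{e(M)}2\Big)\ \ge\ i_m+\nu_m+1.\tag{2.1}$$

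By the equivariant splitting lemma [GM], which does not require the critical point to be isolated, there is a $\mathbf Z_m$-equivariant chart centered at $y^m$ in which
$$f=mc+|x_+|^2-|x_-|^2+h_m(x_0),\qquad x_-\in\mathbf R^{i_m},\quad x_0\in\mathbf R^{\nu_m},\quad h_m(0)=0.\tag{2.2}$$

## 3. Sublevel sets at a gap of the spectrum

Fix a systole $y$ and $m\in\mathbf N$. Put
$$T=mc,\qquad D=D^T,\qquad \Omega=\{f<T+c\}.$$

**Lemma 3.1.** (i) *For every open neighborhood $U$ of $y^m$, the inclusion $D\setminus U\to\Omega$ is null-homotopic.*

(ii) *The inclusion $D\to\Omega\cup\{y^{m+1}\}$ is null-homotopic.*

*Proof.* We use the description (1.4). For $v\in D$, let $u\in L^2([0,T])$ be the representative of $\rho(v)$ of norm one. We deform $u$ in $X^{T+c}$ in two steps.

*Step 1. Making room.* For $0\le\lambda\le c$, define
$$u_\lambda(s)=\frac T{T+\lambda}\,u\Big(\frac{Ts}{T+\lambda}\Big)\ \text{ on }[0,T+\lambda],\qquad u_\lambda=0\ \text{ on }(T+\lambda,T+c].$$
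The area is unchanged, and $\int G(-Ju)$ is multiplied by $T/(T+\lambda)$. So $u_\lambda\in X^{T+c}$. The map $v\mapsto u_c$ is $\rho$ followed by the inclusion $X^T\subset X^{T+c}$.

No $u_\lambda$ is a critical point of $Q_{T+c}$. For $\lambda>0$ the inequality (1.4) is strict, and $u_0$ vanishes on an interval.

*Step 2. Appending the systole.* For $0\le\lambda\le1$, define
$$\tilde u_\lambda=(1-\lambda)u\ \text{ on }[0,T],\qquad \tilde u_\lambda=\lambda\dot y\ \text{ on }(T,T+c].$$
Both pieces are velocities of closed loops, so their areas add. The first piece satisfies (1.4), and the second satisfies it with equality. Hence $\tilde u_\lambda\in X^{T+c}$. Moreover $\tilde u_0=u_0$, and $\tilde u_1$ does not depend on $v$.

Suppose $\tilde u_\lambda$ is a critical point of $Q_{T+c}$. Then it is the velocity of a nonzero periodic solution $z$ of $\dot z=JH'(z)$. This velocity vanishes nowhere, so $0<\lambda<1$. On $(T,T+c]$ we have $H'(z)=\lambda H'(y)=H'(\lambda y)$, and therefore $z=\lambda y$ there. By uniqueness, $z=\lambda y$ for all time. Thus $v=y^m$, and the critical point is $y^{m+1}$.

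Apply $\mathrm{pr}$ to these two homotopies. By Lemma 2.1 (i) and (ii), we obtain a null-homotopy of $D\to D^{T+c}$ which meets $K_{T+c}$ only at $y^{m+1}$, and only along the track of $y^m$. Now compose with the time-one map of a flow which fixes the critical points of $f$ and strictly decreases $f$ elsewhere. This moves $D^{T+c}\setminus K_{T+c}$ into $\Omega$. Both statements follow. $\square$

**Theorem 3.1.** *Suppose $\mathrm{Spec}(\Sigma)\cap(T,T+c)=\emptyset$, where $T=mc$. Then the following hold for every systole $y$.*

(i) *For $T\le t<T+c$ and every coefficient field, $D^t$ has the cohomology of a sphere of odd dimension*
$$i_m+\nu_m=i_{m+1}-1.\tag{3.1}$$

(ii) *The function $h_m$ in (2.2) satisfies $h_m\le0$ near $0$.*

*Proof.* For $T<t<T+c$, the inclusions among the sets $D^t$ and $\Omega$ are homotopy equivalences. By continuity of cohomology, restriction gives an isomorphism
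$$H^*(\Omega)\xrightarrow{\ \cong\ }H^*(D).\tag{3.2}$$
Let $j\ge0$ be such that $\tilde H^j(D)\ne0$.

*Claim 1. $j\ge i_{m+1}-1$.*

Use the chart (2.2) at $y^{m+1}$. Let
$$V=\{|x_+|<r/2,\ |x_-|<r,\ |x_0|<r_0\},$$
where $r$ is small and $r_0$ is so small that $|h_{m+1}|<r^2/2$ on $V$. By Lemma 3.1 (ii) and (3.2), the restriction $\tilde H^j(\Omega\cup V)\to\tilde H^j(\Omega)$ is zero. Since $V$ is contractible, $\tilde H^j(\Omega)$ therefore injects into
$$H^{j+1}(\Omega\cup V,\Omega)\cong H^{j+1}(V,V\cap\Omega)\cong\tilde H^j(V\cap\Omega).$$
The open set $V\cap\Omega$ is given by $|x_-|^2>|x_+|^2+h_{m+1}(x_0)$.

Remove from it the closed submanifold $\{x_-=0\}$, which has codimension $i_{m+1}$. This does not change cohomology in degrees $\le i_{m+1}-2$. What remains is a bundle of spherical shells over a contractible base, homotopy equivalent to $S^{i_{m+1}-1}$. So $\tilde H^j(V\cap\Omega)=0$ for $j\le i_{m+1}-2$, and the claim follows.

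By (2.1) and $\nu_m\geq1$, Claim 1 gives in particular $j\ge1$.

*Claim 2. $j\le i_m+\nu_m$, and equality implies $h_m\le0$ near $0$.*

Use the chart (2.2) at $y^m$. Let
$$U=\{|x_+|<2r,\ |x_-|<r,\ |x_0|<r_0\},$$
with $|h_m|<r^2$ on $U$. By Lemma 3.1 (i) and (3.2), the restriction $H^j(D)\to H^j(D\setminus U)$ is zero. Hence $H^j_c(D\cap U)\to H^j(D)$ is onto, where $H_c$ denotes cohomology with compact supports.

The set $D\cap U$ is given by $|x_+|^2\le|x_-|^2-h_m(x_0)$, and the right side is less than $2r^2$. Shrinking $x_+$ to $0$ is thus a proper deformation retraction of $D\cap U$ onto
$$Z=\{(x_-,x_0)\mid |x_-|<r,\ |x_0|<r_0,\ |x_-|^2\ge h_m(x_0)\}.$$
This is a closed subset of an open cell $P$ of dimension $i_m+\nu_m$. By duality,
$$0\ne H_c^j(Z)\cong H_{i_m+\nu_m-j}(P,P\setminus Z).$$
So $j\le i_m+\nu_m$. In the case of equality we must have $Z=P$. Taking $x_-=0$ then gives $h_m\le0$ for $|x_0|<r_0$. This proves the claim.

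For $T<t<T+c$, the set $D^t$ is a nonempty compact manifold with boundary, on which $S^1$ acts without fixed points. Its Euler characteristic is therefore zero, so $\tilde H^*(D)\ne0$. The two claims and (2.1) give, for every $j$ with $\tilde H^j(D)\neq0$,
$$i_m+\nu_m\le i_{m+1}-1\le j\le i_m+\nu_m .$$
Thus (3.1) holds, (ii) holds, and $\tilde H^*(D)$ is concentrated in a single degree. As the reduced Euler characteristic is $-1$, this degree is odd and the rank is one. $\square$

## 4. The index jump of a systole

In this section we assume (1.2). The interval $(L-c,L+c)$ contains a positive multiple of $c$, so $L=kc$ for some $k\in\mathbf N$. Let $B=\mathrm{Fix}(\varphi_c)$ be the union of the systoles. The flow induces a free action of $\mathbf R/c\mathbf Z$ on $B$.

**4.1. The manifold of systoles.**

**Lemma 4.1.** *The space $B$ carries the structure of a closed smooth manifold for which the circle action and the inclusion $B\to\Sigma$ are smooth. Its dimension along a systole $y$ is $\nu_1=\nu(\gamma_y,1)-1$.*

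*Proof.* By (1.3), we have $f\ge L$ on $O^{\mathbf Z_k}$. The points of $O^{\mathbf Z_k}$ where $f=L$ are critical for $f$, by symmetry. They are exactly the $k$-th iterates of systoles, and we identify $B$ with this compact set.

Consider the equivariant chart (2.2) at $y^k$. Since $f\ge L$ on the fixed subspace, the $x_-$-space contains no nonzero fixed vector, and $h_k\ge0$ on the fixed part of the $x_0$-space. By (1.2), Theorem 3.1 applies with $m=k$ and gives $h_k\le0$ near $0$. So $h_k$ vanishes near $0$ on the fixed part of the $x_0$-space.

It follows that, near $y^k$, the set $B$ coincides with this fixed part. Its vectors correspond to the $c$-periodic solutions of the linearized system, modulo the radial solution. Its dimension is therefore $\nu_1$. The map $B\to\Sigma$ is smooth by Lemma 2.1 (iii). $\square$

**Lemma 4.2.** *$B$ is a rational cohomology sphere of odd dimension $2s-1$.*

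*Proof.* There is no period in $(c,c+c/k)$, since $k$ times such a period would lie in $(L,L+c)$. Choose $q=2^a$ with $qc/k>2L$. Then for some $j\in\mathbf N$ the number $t=jL+c/2$ satisfies
$$c<t/q<c+c/k .$$

By Theorem 3.1, $D^t$ is a mod $2$ cohomology sphere. By Theorem 6.5, so is its $\mathbf Z_q$-fixed set. By Lemma 2.1 (i) and (1.3), this fixed set is homotopy equivalent to $D^{t/q}$. There is no critical value in $(c,t/q]$, so $D^{t/q}$ has the cohomology of $D^c\cong B$.

Thus the closed manifold $B$ is a mod $2$ cohomology sphere. Its Euler characteristic is zero because of the free circle action, so its dimension is odd. The rational Betti numbers are bounded by the mod $2$ Betti numbers and have the same alternating sum. The lemma follows. $\square$

**Lemma 4.3.** *There is a systole $y$ for which*
$$\nu(\gamma,1)=2s,\qquad S^+_M(1)=s .\tag{4.1}$$

*Proof.* Lemmas 4.1 and 4.2 give $\nu(\gamma,1)=2s$ for every systole.

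The form $\alpha=\frac12(Jx,dx)$ is invariant under the flow on $\Sigma$ and takes the value $1$ on $JH'$. So $\alpha/c$ pulls back to a connection form on the circle bundle $B\to B/S^1$. By Lemma 4.2 and the Gysin sequence, the $(s-1)$-st power of its Euler class is nonzero. Hence the pullback of $d\alpha$ to $B$ has rank $2s-2$ at some point. Let $y$ be the systole starting at that point.

Let $W=\ker(M-I)$, a space of dimension $2s$. It contains the symplectic plane spanned by $y(0)$ and $\dot y(0)$. The symplectic complement of this plane is the contact hyperplane $\ker\alpha\cap T_{y(0)}\Sigma$.

The differential of $B\to\Sigma$ takes values in $W\cap T_{y(0)}\Sigma$. Hence $d\alpha$ has rank $2s-2$ on the intersection of $W$ with the contact hyperplane. That intersection has dimension $2s-2$, so $W$ is a symplectic subspace.

Consequently $M$ is the symplectic direct sum of the identity on $W$ and a matrix without the eigenvalue $1$. Theorem 6.4 gives $S_M^+(1)=s$. $\square$

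**4.2. The length of the index jump.** The next lemma is the index jump of [LZ, Theorem 4.3] for one path, with a divisibility condition on the iteration time. We derive it directly.

**Lemma 4.4.** *For the systole of Lemma 4.3, there are arbitrarily large multiples $l$ of $k$ such that*
$$(i_{l+1}-1)-(i_{l-1}+\nu_{l-1})=2n.\tag{4.2}$$

*Proof.* Let $a$ range over the finitely many numbers in $(0,1)$ for which $e^{2\pi\sqrt{-1}a}$ is an eigenvalue of $M$. Choose $\delta>0$ smaller than all the numbers $a$ and $1-a$. By Dirichlet's approximation theorem, there are arbitrarily large multiples $l$ of $k$ such that every $la$ is within $\delta$ of an integer $p_a$. Then
$$p_a-1<(l-1)a<p_a<(l+1)a<p_a+1 .$$

It follows that $\nu(\gamma,l-1)=\nu(\gamma,1)$, and that $\lceil(l+1)a\rceil-\lceil(l-1)a\rceil=1$ for every $a$. Theorem 6.2 then gives
$$i(\gamma,l+1)-i(\gamma,l-1)=2\big(i(\gamma,1)+S^+_M(1)\big).$$
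Using $i(\gamma,1)=n$ and (4.1), we find that the left side of (4.2) equals
$$i(\gamma,l+1)-i(\gamma,l-1)-\nu(\gamma,l-1)=2n+2s-2s=2n.\qquad\square$$

## 5. Proof of the main results

Let $\mathfrak e\in H^2(BS^1;\mathbf Q)$ be the Euler class. For a nonempty compact invariant subset $Y$ of the unit sphere of $F$, the Fadell–Rabinowitz index is
$$\mathrm{ind}\,Y=\min\{p\mid\mathfrak e^p=0\text{ in }H^*_{S^1}(Y;\mathbf Q)\}.$$
It is finite, since $\mathfrak e$ is nilpotent on that sphere.

By the Gysin sequence, multiplication by $\mathfrak e$ is injective on $H^d_{S^1}(Y;\mathbf Q)$ whenever $H^{d+1}(Y;\mathbf Q)=0$. Together with nilpotency, this has two consequences.

(a) If $H^d(Y;\mathbf Q)=0$ for all $d\ge2p+1$, then $\mathrm{ind}\,Y\le p$.

(b) If $Y$ is a rational cohomology sphere of dimension $2p-1$, then $\mathrm{ind}\,Y=p$.

*Proof of Theorem 1.2.* Take $y$ and $l\ge2$ from Lemma 4.4, and put $T=lc\in L\mathbf N$. By (1.2), both $(T-c,T)$ and $(T,T+c)$ are gaps of the spectrum.

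Theorem 3.1 shows that $D^{T-c/2}$ and $D^{T+c/2}$ are rational cohomology spheres, of odd dimensions $i_{l-1}+\nu_{l-1}$ and $i_{l+1}-1$ respectively. By (4.2) and (b),
$$\mathrm{ind}\,D^{T+c/2}-\mathrm{ind}\,D^{T-c/2}=n .$$
The only critical value between these two levels is $T$. Theorem 6.6 therefore gives $\mathrm{ind}\,K_T\ge n$.

Now $K_T$ is homeomorphic to the closed subset $\mathrm{Fix}(\varphi_T)$ of $\Sigma\cong S^{2n-1}$. If this subset were proper, its cohomology would vanish in all degrees $\ge2n-1$. Then (a) would give $\mathrm{ind}\,K_T\le n-1$, a contradiction. Hence $\varphi_T=\mathrm{id}$, and $\Sigma$ is Besse.

If $\mathrm{Spec}(\Sigma)\subset c\mathbf N$, then (1.2) holds with $L=c$. $\square$

*Proof of Theorem 1.1.* Let $(t,x)$ be a closed characteristic and $j\in\mathbf N$. Since $jL$ is also a period of $x$, the number $|t-jL|$ is either zero or a period of $x$. In the second case it is at least $c$. So (1.2) holds, and by Theorem 1.2 every characteristic is closed. By hypothesis, each of them has period $L$. $\square$

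*Proof of Corollary 1.1.* In (i), the minimal period is a common period. By Theorem 1.1 every characteristic is closed, and by hypothesis they all have that minimal period. In (ii), if the minimal periods take finitely many, pairwise commensurable values, then they have a common multiple. Theorem 1.1 then shows that $\Sigma$ is Besse. $\square$

*Proof of Theorem 1.3.* For every systole, (3.1) says that both inequalities in (2.1) are equalities. Hence $e(M)=2n$. $\square$

## 6. Appendix. Results from index theory and equivariant topology

In Theorems 6.2 and 6.3, $\gamma$ is any path in $\mathrm{Sp}(2n)$ starting at $I$, and $M$ is its end point.

**Theorem 6.1** ([Bro]; [Lo1, Lemma 1.3]; see also [Lo2]). *Let $R(s)$ be a continuous $1$-periodic family of positive definite symmetric matrices. Let $\gamma$ be the fundamental solution of $\dot z=JR(s)z$ on $[0,1]$. Then the quadratic form*
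$$w\mapsto\int_0^1(R(s)^{-1}Jw,Jw)\,ds-2A(w)$$
*on $E$ has Morse index $i(\gamma,1)-n$ and nullity $\nu(\gamma,1)$.*

**Theorem 6.2** ([LZ, Theorems 2.1 and 6.3]). *Put $C(M)=\sum_{0<a<1}S^-_M(e^{2\pi\sqrt{-1}a})$. For all $m\in\mathbf N$,*
$$i(\gamma,m)=m\big(i(\gamma,1)+S^+_M(1)-C(M)\big)+2\sum_{0<a<1}\lceil ma\rceil\,S^-_M(e^{2\pi\sqrt{-1}a})-S^+_M(1)-C(M),$$
$$\nu(\gamma,m)=\sum_{\omega^m=1}\dim_{\mathbf C}\ker(M-\omega I).$$

**Theorem 6.3** ([LZ, Theorem 2.2]). *For all $m\in\mathbf N$,*
$$i(\gamma,m+1)-i(\gamma,m)-i(\gamma,1)\ge\nu(\gamma,m)-\frac{e(M)}2 .$$

**Theorem 6.4** ([Lo2, Chapter 9]). *Splitting numbers are invariant under symplectic conjugation and additive under symplectic direct sums. One has $S^\pm_M(\omega)=0$ if $\omega$ is not an eigenvalue of $M$, and $S^+_{I_2}(1)=1$.*

**Theorem 6.5** (Smith; [Bre, Chapter III]). *Let a finite $2$-group act on a compact finite-dimensional metric space with the mod $2$ cohomology of a sphere. Then the fixed set is empty or has the mod $2$ cohomology of a sphere.*

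**Theorem 6.6** ([FR]; see also [Ek, §V.3]). *If $T$ is the only critical value of $f$ in $[t_1,t_2]$, and $t_1<T<t_2$, then*
$$\mathrm{ind}\,D^{t_2}\le\mathrm{ind}\,D^{t_1}+\mathrm{ind}\,K_T .$$
This follows from the equivariant deformation lemma and the monotonicity, continuity and subadditivity of the index.
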